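\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calH}{\mathcal{H}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\title{Hilbert schemes of toric and del Pezzo surfaces,\\
their effective cones, and a tropical trace formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Huizenga determined the effective cone of the Hilbert scheme of $n$ points
on the projective plane. We determine this cone for all $n$, together with
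the number of sections of every line bundle, for all smooth projective toric
surfaces and all del Pezzo surfaces of degree at least two. The sections
are counted by lattice points of a polytope whose inequalities are min-plus
traces. The proof follows a piecewise unimodular transformation along a
series of nearest neighbor interchanges on the theta graph.
\end{abstract}

\section{Introduction}\label{sec:intro}

For a smooth complex projective surface $S$ and $n\ge2$, the \emph{Hilbert
scheme} $S^{[n]}$ parametrizes the subschemes of $S$ of length $n$. A
divisor $D$ on $S$ induces a divisor $D^{[n]}$ on $S^{[n]}$, and the
nonreduced subschemes form a divisor $B$. If $S$ is rational, then by
Fogarty~\cite{Fog} every line bundle on $S^{[n]}$ has the form
\[ L(D,m)=D^{[n]}-\tfrac m2B,\qquad m\in\ZZ . \]
For $m\le0$ its space of sections is $\mathrm{Sym}^nH^0(S,D)$, so we assume
$m\ge1$. The \emph{effective cone} is the real cone spanned by the classes
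of the line bundles that have a nonzero section.

The Euler characteristic of $L(D,m)$ is given by universal
formulas~\cite{EGL}, but it does not determine $h^0$ outside the nef cone.
Huizenga~\cite{Hui} found the effective cone for $S=\PP^2$ and all $n$.
Bertram and Coskun~\cite{BC} studied Hirzebruch and del Pezzo surfaces and
found it for special values of $n$, and Ryan~\cite{Ryan} found it for
$\PP^1\times\PP^1$ and $n\le16$. For toric surfaces, Cavey~\cite{Cav} gave
a polytope that bounds the sections from above. He conjectured that the
bound is sharp for $\PP^2$ and the Hirzebruch surfaces
\cite[Conj.~4.10]{Cav}, and he counted the sections of ample bundles in
the Hirzebruch case~\cite{Cav2}. The blow-up of $\CC^2$ at a point was
treated recently in~\cite{CGOT}. These works address cases of the following
question.

\begin{question}\label{q}
Let $S$ be a toric surface or a del Pezzo surface. What is the effective
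cone of $S^{[n]}$? More precisely, what is $h^0(S^{[n]},L(D,m))$?
\end{question}

We answer it for all these surfaces except the del Pezzo surfaces of degree
one.

Let $\Sigma\subset\ZZ^2$ be the set of primitive ray generators of a smooth
projective toric surface, with torus coordinates $x,y$ and boundary curves
$D_w$, $w\in\Sigma$. Let $X$ be its blow-up at $s\ge0$ distinct points
$y=\alpha_1,\dots,\alpha_s\in\CC^*$ of the curve $D_{(1,0)}$. (We require
$(1,0)\in\Sigma$ only if $s>0$.) Every divisor class on $X$ can be written
as
\[ D=\sum_{w\in\Sigma}c_wD_w-\sum_{i=1}^sk_iE_i, \]
where the $D_w$ are pulled back and the $E_i$ are the exceptional curves.
Put $e_i=k_i-c_{(1,0)}$, and write $\gamma_+=\max\{\gamma,0\}$. For a
nondecreasing $p\in\RR^n$, let $\delta_{ij}(p)=(m-|p_i-p_j|)_+$ and
\[
\lambda_j(p)=\sum_{i<j}\delta_{ij}(p),\qquad
\mu_j(p)=\sum_{i>j}\delta_{ij}(p),\qquad
\varphi_j(p)=\sum_{i=1}^s(e_i-p_j)_+ .
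\]
Given also $r\in\RR^n$, put
\[ t=r+\lambda(p)+\mu(p)+\varphi(p). \]
One may picture $n$ vertical segments, the $j$-th going from $(p_j,r_j)$ up
to $(p_j,t_j)$. A \emph{configuration} is a pair $(p,r)\in\ZZ^n\times\ZZ^n$
such that $p$ is nondecreasing and $r_j\le r_{j+1}$ whenever $p_j=p_{j+1}$.
Thus it is a multiset of $n$ lattice points, listed in lexicographic order.

For coprime integers $a,b$ with $b>0$, let
$a_l=\lfloor la/b\rfloor-\lfloor(l-1)a/b\rfloor$. The \emph{tropical
trace} is
\[
T_{a,b}(p,r)=\min\ \sum_{l=1}^b
\Big(a_l\,p_{j_l}+r_{j_l}+(p_{j_l}-p_{j_{l-1}}-m)_+\Big),
\]
where the minimum is over all $j_0,\dots,j_b\in\{1,\dots,n\}$ with
$j_0=j_b$. It is the trace of a min-plus product of $b$ matrices of size
$n$, and it depends only on the multiset of points $(p_j,r_j)$. For a
primitive vector $w=(a,b)$, define
\[
h_w(p,r)=\begin{cases}
T_{a,b}(p,r)&\text{if } b>0,\\
T_{a,-b}(p,-t)&\text{if } b<0,\\
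\min_j a\,p_j&\text{if } b=0,
\end{cases}
\]
and consider the system
\begin{equation}\label{eq:system}
h_w(p,r)\ge-c_w\qquad\text{for all } w\in\Sigma .
\end{equation}

\begin{thm}\label{thm:toric}
For every $D$ and every $m\ge1$, the dimension of $H^0(X^{[n]},L(D,m))$ is
the number of configurations that satisfy~\eqref{eq:system}.
\end{thm}

The case $s=0$ covers all smooth projective toric surfaces. If moreover
$|b|\le1$ for every ray, then~\eqref{eq:system} reduces to the inequalities
of Cavey's conjecture. Our subject is the remaining rays, each of which
couples $|b|$ points at a time. They are also what gives access to the
nontoric del Pezzo surfaces.

A del Pezzo surface of degree two is a blow-up of $\PP^2$ at seven points.
By the action of the Weyl group, for any class $D$ the blow-down can be
chosen so that $D$ is in \emph{standard form}:
\[
D=dH-\sum_{i=1}^7k_iE_i,\qquad k_1\ge\dots\ge k_7,\qquad d\ge k_1+k_2+k_3 .
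\]
A del Pezzo surface of higher degree is reduced to this case by blowing up
general points and pulling back $D$, which does not change the sections of
$L(D,m)$ (see~\eqref{eq:sections} below).

\begin{thm}\label{thm:dP}
Let $S$ be a del Pezzo surface of degree two and let $D$ be in standard
form. For a configuration $(p,r)$, put
$t_j=r_j+\sum_{i\ne j}\delta_{ij}(p)+(k_6-p_j)_++(k_7-p_j)_+$.
Then $h^0(S^{[n]},L(D,m))$ is the number of configurations such that, for
all $i\le j$,
\begin{gather*}
0\le p_j\le d-k_1,\qquad r_j\ge(p_j-d+k_1+k_2)_+,\qquad
t_j\le d-\max\{p_j,k_4\},\\
r_i+r_j\ \ge\ \min\{p_j,p_i+m\}-d+k_1+k_2+k_3,\\
t_i+t_j\ \le\ 2d-k_4-k_5-\min\{p_j,p_i+m\}.
\end{gather*}
\end{thm}

We will see that this system is an instance of~\eqref{eq:system}. In either
setting, let $\calP(D,m)$ be the set of points $(p,r+\lambda(p))$, where
$(p,r)$ runs over the real solutions with $p$ nondecreasing. This definition
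makes sense for real $D$.

\begin{thm}\label{thm:cone}
Let the surface and $D$ be as in Theorem~\ref{thm:toric} or
Theorem~\ref{thm:dP}.
\begin{enumerate}
\item[(a)] The set $\calP(D,m)$ is a convex rational polytope. If $L(D,m)$
is big, then $\calP(D,m)$ is a Newton--Okounkov body of $L(D,m)$.
\item[(b)] Allow $D$ to be real. Then $D^{[n]}-\frac12B$ is in the
effective cone if and only if $\calP(D,1)\neq\emptyset$.
\end{enumerate}
\end{thm}

Our strategy comes from Fernandes, de Pina, Ram\'irez Alfons\'in, and
Robins~\cite{FPRR}. They compare the polytopes of two cubic graphs by
joining the graphs through nearest neighbor interchanges (NNIs) and
attaching a piecewise unimodular map to each move. Here the condition
imposed by a ray $w$ is evident in a coordinate system that starts with
$w$. Coordinate systems give theta graphs on a torus, and we carry the
condition back to a fixed system one local move at a time.

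Section~\ref{sec:minimal} reduces the count to a problem on Newton
polytopes, and Section~\ref{sec:pu} describes the piecewise unimodular map.
Theorems~\ref{thm:toric}, \ref{thm:dP}, and~\ref{thm:cone} are proved in
Sections~\ref{sec:nni}, \ref{sec:dP}, and~\ref{sec:cone}. We end with open
problems in Section~\ref{sec:remarks}.

\section{Minimal Newton polytopes}\label{sec:minimal}

Outside codimension two, $S^{[n]}$ is the quotient by the symmetric group
of the blow-up of $S^n$ along the diagonals. The bundle $\mathcal O(-B/2)$
pulls back to the ideal of the exceptional divisor, twisted by the sign
character. This gives the standard description
\begin{equation}\label{eq:sections}
H^0(S^{[n]},L(D,m))=\left\{f\in H^0(S,D)^{\otimes n}:
\begin{array}{l}
\sigma f=\sgn(\sigma)^mf\text{ for all permutations }\sigma,\\
f\text{ has order}\ge m\text{ along the diagonals}
\end{array}\right\}.
\end{equation}

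Consider Laurent polynomials $f$ in $x_1,y_1,\dots,x_n,y_n$. We write an
exponent as $z=(z_1,\dots,z_n)$ with $z_j=(p_j,q_j)$, or as $(p,q)$, and we
denote the Newton polytope of $f$ by $N(f)$. Let $I=(x_1-x_2,\,y_1-y_2)$ and
\[ V=\{f\in I^m:\ \sigma f=\sgn(\sigma)^mf\text{ for all }\sigma\}. \]
Let $W$ consist of those $f\in V$ whose $(x_1,y_1-\alpha_i)$-adic order is
at least $e_i$ for each $i$. Equivalently, for each $p\in\ZZ^n$ the
coefficient of $x^p$ in $f$ is divisible by
$\prod_{i,j}(y_j-\alpha_i)^{(e_i-p_j)_+}$. For $s=0$ we have $W=V$.
By~\eqref{eq:sections},
\begin{equation}\label{eq:WP}
H^0(X^{[n]},L(D,m))=\{f\in W: N(f)\subseteq P^n\},
\end{equation}
where $P=\{z\in\RR^2: w(z)\ge-c_w\text{ for all }w\in\Sigma\}$.

An \emph{order} will mean a total order on $\ZZ^{2n}$ compatible with
addition. The \emph{trailing exponent} of $f\ne0$ is its least exponent. It
is a vertex of $N(f)$, and the least lattice point of $N(f)$. The dimension
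of the space~\eqref{eq:WP} is the number of its trailing exponents.

This space is the kernel of a finite matrix over
$\ZZ[\alpha_1^{\pm1},\dots,\alpha_s^{\pm1}]$, which expresses the symmetry
and the vanishing of Taylor coefficients. Invert $2$, the differences of
the $\alpha_i$, and all nonzero minors of this matrix, and reduce modulo a
maximal ideal. The set of trailing exponents does not change. So, until the
end of Section~\ref{sec:nni}, \emph{we take $V$ and $W$ over a finite field
$\FF$ of odd characteristic}.

Fix an order and a trailing exponent $g$ of $W$. Among the polytopes $N(f)$,
where $f\in W$ has trailing exponent $g$, we call \emph{minimal} one that
is minimal under inclusion. The next lemma is a form of valuative
independence, a property established for cluster varieties in~\cite{CMMM}
and for Calabi--Yau pairs in~\cite{BL}. We prove the version we need
directly. The operator $\kappa$ in the proof is a Frobenius splitting; such
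splittings of Hilbert schemes go back to Kumar and Thomsen~\cite{KT}.

\begin{lem}\label{lem:minimal}
Let $N$ be a minimal polytope with least vertex $g$.
\begin{enumerate}
\item[(a)] We have $N\subseteq N(f')$ for every $f'\in W$ with trailing
exponent $g$. In particular, $g$ determines $N$.
\item[(b)] The polytope $N$ is also minimal for every other order.
\end{enumerate}
\end{lem}

\begin{proof}
Write $N=N(f)$ with $f\in W$. Let $Q$ be a power of $|\FF|$. Let $\kappa$ be
the linear map that divides the exponent of a monomial by $Q$ if this is
possible, and sends the monomial to zero otherwise. Then
$\kappa(f_1^Qf_2)=f_1\kappa(f_2)$ for all $f_1,f_2$. The polynomial
\[ F=\kappa(f^{Q-1}f') \]
has trailing exponent $g$. We claim that $F\in W$.

Since $Q$ is odd, $F$ has the required symmetry. The coefficient of
$x_1^{Qh}$ in $f^{Q-1}f'$ is divisible by $(y_1-\alpha_i)^{Q(e_i-h)_+}$, so
$F$ satisfies the conditions at the $\alpha_i$. If $a+b=Qm$, then
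$\lfloor a/Q\rfloor+\lfloor b/Q\rfloor\ge m-1$. Hence
$F\in\kappa(I^{Qm})\subseteq I^{m-1}$. The transposition $(1\,2)$ acts on
$I^{m-1}/I^m$ by $(-1)^{m-1}$ and on $F$ by $(-1)^m$. Therefore $F\in I^m$,
as claimed.

Now $N(F)\subseteq(1-\frac1Q)N+\frac1QN(f')$. For large $Q$, every lattice
point of the right side lies in $N$. So $N(F)\subseteq N$, and minimality
gives $N=N(F)\subseteq(1-\frac1Q)N+\frac1QN(f')$. Comparing support
functions, we get (a).

For (b), let $g'$ be the least vertex of $N$ in another order. Suppose that
$f'\in W$ satisfies $g'\in N(f')\subsetneq N$. By minimality,
$g\notin N(f')$. For a suitable scalar $c$, the exponent $g'$ does not occur
in $f-cf'$, while $g$ does. This contradicts the minimality of $N$.
\end{proof}

\section{A piecewise unimodular transformation}\label{sec:pu}

Let $\prec$ be the lexicographic order on $(p_1,\dots,p_n,q_1,\dots,q_n)$,
and let $\prec'$ be the lexicographic order on
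$(p_1,\dots,p_n,-q_1,\dots,-q_n)$. A \emph{block} of $p$ is a maximal set of
indices on which $p$ is constant. For a configuration $(p,r)$, let $r^*$ be
obtained by reversing $r$ inside each block. The next lemma shows that
changing $\prec$ to $\prec'$ acts on trailing exponents by the piecewise
unimodular map
\begin{equation}\label{eq:pu}
(p,\ r+\lambda(p))\ \longmapsto\ (p,\ r^*+\mu(p)+\varphi(p)).
\end{equation}
For $s=0$ and over $\CC$, the first assertion of the lemma is due to
Cavey~\cite{Cav}, and we adapt his method.

\begin{lem}\label{lem:pu}
The $\prec$-trailing exponents of $W$ are the points $(p,r+\lambda(p))$,
where $(p,r)$ is a configuration. The minimal polytope $N$ with this least
vertex has all its $x$-exponents in $[p_1,p_n]$, and its $\prec'$-least
vertex is given by~\eqref{eq:pu}.
\end{lem}

\begin{proof}
Let $0\ne f\in W$, let $p$ be its lexicographically least $x$-exponent, and
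let $F(y)$ be the coefficient of $x^p$. By symmetry, $p$ is nondecreasing.

Fix $i<j$. Take the part of $f$ that has degree $p_l$ in $x_l$ for all
$l\ne i,j$, and total degree $p_i+p_j$ in $x_i,x_j$. By homogeneity it lies
in $(x_i-x_j,y_i-y_j)^m$. By the choice of $p$ and by symmetry, its
exponents of $x_i$ and $x_j$ are at least $p_i$. Divide it by
$(x_ix_j)^{p_i}$ and set $x_j=1$. We get a polynomial in $x_i$ of degree at
most $p_j-p_i$, in which the coefficient of $(x_i-1)^h$ is divisible by
$(y_i-y_j)^{(m-h)_+}$. So $(y_i-y_j)^{\delta_{ij}(p)}$ divides $F$. It
follows that $F=\Theta G$, where
\[
\Theta=\prod_{i<j}(y_i-y_j)^{\delta_{ij}(p)}
\prod_{i,j}(y_j-\alpha_i)^{(e_i-p_j)_+}
\]
and $G$ lies in the ring $\Lambda(p)$ of Laurent polynomials in $y$ that
are symmetric in each block of $p$. The lexicographically least and
greatest exponents of $\Theta$ are $\lambda(p)$ and $\mu(p)+\varphi(p)$.
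So the trailing exponent of $f$ has the stated form.

Conversely, we show that every $G\in\Lambda(p)$ occurs. For an integer $c$
and $0\le h<m$, put $c^{(h)}=\lfloor(c+h)/m\rfloor$. Then
\[
\sum_hc^{(h)}=c,\qquad
\sum_h\big(e_i^{(h)}-p_j^{(h)}\big)_+=(e_i-p_j)_+,\qquad
\#\{h:p_i^{(h)}=p_j^{(h)}\}=\delta_{ij}(p).
\]
For $\nu\in\ZZ^n$, consider the determinant
\begin{equation}\label{eq:det}
\det\Big(x_l^{\,p_j^{(h)}}\,y_l^{\,\nu_j}
\prod_{i}(y_l-\alpha_i)^{(e_i^{(h)}-p_j^{(h)})_+}\Big)_{l,j}.
\end{equation}
A product of such determinants, one for each $h$, lies in $W$. Its
$x$-exponents have entries in $[p_1,p_n]$ and are lexicographically at
least $p$. Alternants span the symmetric multiples of the Vandermonde
product. Hence the coefficients of $x^p$ in these products span
$\Theta\Lambda'$, where $\Lambda'$ is the ring generated by the rings
$\Lambda(p^{(h)})$.

If $j$ ends a block of $p$, it ends a block of some $p^{(h)}$. So $\Lambda'$
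contains $(y_1\cdots y_j)^{-1}$ and the coefficients of the polynomial
$\prod_{i\le j}(\zeta-y_i)$ in $\zeta$. Dividing these monic polynomials by
one another, we obtain the elementary symmetric functions of each block.
Thus $\Lambda'=\Lambda(p)$.

Given a configuration $(p,r)$, we may therefore choose $f$ in the span of
the products so that $G$ is the sum over the orbit of $y^r$. The two
trailing exponents of $f$ are the two sides of~\eqref{eq:pu}. Let
$N=N(f_0)$ be the minimal polytope. Lemma~\ref{lem:minimal} gives
$N\subseteq N(f)$, which bounds the $x$-exponents of $N$. The polynomial
$G$ belonging to $f_0$ contains $y^r$, and hence $y^{r^*}$. So the
$\prec'$-trailing exponent of $f_0$ is at most that of $f$, and the
inclusion $N\subseteq N(f)$ forces equality.
\end{proof}

\begin{lem}\label{lem:interleave}
The $\prec$-least vertex of a minimal polytope of $V$ is also least for the
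lexicographic order on $(p_1,q_1,p_2,q_2,\dots,p_n,q_n)$.
\end{lem}

\begin{proof}
Let the vertex be $(p,r+\lambda(p))$. We write $r=\sum_hr^h$ so that each
$(p^{(h)},r^h)$ is a configuration. To do so, give $r_1$ to $r^0$, and give
the increment $r_{j+1}-r_j$ to an $h$ with $p_j^{(h)}<p_{j+1}^{(h)}$. If
there is no such $h$, then $p_j=p_{j+1}$ and the increment is nonnegative,
so we may give it to $r^0$.

In~\eqref{eq:det}, with $s=0$, take
$\nu_j=r^h_j+\#\{i<j:p_i^{(h)}=p_j^{(h)}\}$. The points $(p_j^{(h)},\nu_j)$
strictly increase lexicographically, so the diagonal term is least in both
orders. The product over $h$ therefore has trailing exponent
$(p,r+\lambda(p))$ in both orders. Its Newton polytope contains the minimal
one, and the lemma follows.
\end{proof}

\section{Nearest neighbor interchanges and traces}\label{sec:nni}

A basis $(u,v)$ of the integral linear forms on $\ZZ^2$ determines a theta
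graph on a torus, with cycles of classes $u$, $v$, and $u+v$. An NNI
performed inside the torus exchanges $u+v$ and $v-u$, and so it leads to
the graph of the basis $(v,-u)$. The shear $(u,v)\mapsto(u,u+v)$ is an NNI
on another edge. Tropical traces are invariant under shears, since
\begin{equation}\label{eq:shear}
T_{a-kb,\,b}(p,r+kp)=T_{a,b}(p,r)\qquad\text{for }k\in\ZZ .
\end{equation}
The next lemma treats the first move. Its proof uses the Lax matrices of
Ruijsenaars and their self-duality~\cite{Rui}, in the form of a rank one
condition as in~\cite{Obl}. That orders of poles should be tropicalized
functions on a dual space is suggested by theta reciprocity~\cite{CMMM}.

\begin{lem}\label{lem:nni}
Let $p,q\in\RR^n$ be nondecreasing, with $p_{j+1}+q_{j+1}\ge p_j+q_j+m$ for
all $j$. Then $T_{0,1}(p,q-\lambda(p))=q_1$, and for coprime $a,b\ge1$,
\[ T_{-a,b}\big(p,\ q-\lambda(p)\big)=T_{b,a}\big(q,\ -p-\mu(q)\big). \]
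\end{lem}

\begin{proof}
By continuity, we may assume that $p$ and $q$ are rational and strictly
increasing. We work with complex Puiseux series in $\varepsilon$, and call
a series \emph{positive} if its lowest coefficient is a positive real
number. The valuation of a sum of positive series is the minimum of their
valuations. We write $[k]=\{1,\dots,k\}$.

Put $\tau=\varepsilon^m$. For positive $\xi_1,\dots,\xi_n$ with strictly
increasing valuations, and for any $\rho_1,\dots,\rho_n$, define the matrix
\[ C(\xi,\rho)_{ij}=\frac{(1+\tau)\,\xi_j\,\rho_j}{\xi_j+\tau\xi_i}. \]
By Cauchy's determinant formula, its principal minors are
\begin{equation}\label{eq:cauchy}
\det C(\xi,\rho)_J=\prod_{j\in J}\rho_j\prod_{\substack{i,j\in J\\ i<j}}
\frac{\tau(\xi_i-\xi_j)^2}{(\xi_i+\tau\xi_j)(\xi_j+\tau\xi_i)} .
\end{equation}
The factor of the pair $i<j$ is positive, of valuation
$\delta_{ij}(\val\xi)$. If the $\rho_j$ are positive, then Cauchy's formula
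shows that all minors of $C(\xi,\rho)$ are positive. The $(i,j)$ entry then
has valuation $\val\rho_j+(\val\xi_j-\val\xi_i-m)_+$, so every tropical
trace can be written as
\begin{equation}\label{eq:trace}
T_{a,b}(\val\xi,\val\rho)=
\val\tr\prod_{l=1}^b\big(C(\xi,\rho)\diag(\xi)^{a_l}\big).
\end{equation}
Now take $\xi_j=\varepsilon^{p_j}$ and
$\rho_j=\varepsilon^{q_j-\lambda_j(p)}$, and put
\[ M=\diag(\xi),\qquad Y=C(\xi,\rho),\qquad Z=M^{-1}. \]
We will compute one trace in two bases.

\medskip\noindent\emph{The eigenvalues of $Y$.}
For $J=\{j_1<\dots<j_k\}$, formula~\eqref{eq:cauchy} gives
\[
\val\det Y_J=\sum_{l=1}^k\Big(q_{j_l}-
\sum_{i<j_l,\ i\notin J}\delta_{ij_l}(p)\Big).
\]
The inner sum has $j_l-l$ terms. Since $\delta_{ij}(p)$ can only grow when
$i$ and $j$ move closer, this sum is at most
$\sum_{i=l}^{j_l-1}\delta_{i,i+1}(p)$. By hypothesis
$\delta_{i,i+1}(p)\le q_{i+1}-q_i$, so it is at most $q_{j_l}-q_l$. Hence
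$\val\det Y_J\ge q_1+\dots+q_k$, with equality for $J=[k]$.

Thus $\tr\bigwedge^kY$ is positive, of valuation $q_1+\dots+q_k$. The case
$k=1$ is the first assertion of the lemma. By the Newton polygon of the
characteristic polynomial, $Y$ has positive eigenvalues
$\eta_1,\dots,\eta_n$ with $\val\eta_j=q_j$.

\medskip\noindent\emph{The matrix $Z$ in an eigenbasis of $Y$.}
Let $M'$ and $Z'$ be the matrices $M$ and $Z$ in such a basis. The $(i,j)$
entry of $ZY+\tau YZ$ is $(1+\tau)\rho_j/\xi_i$, so this matrix has rank
one. Therefore $Z'_{ij}=\beta_i\gamma_j/(\eta_j+\tau\eta_i)$ for some
vectors $\beta,\gamma$. Put $\sigma_j=Z'_{jj}$. The product of the entries
along any closed walk is the same for $Z'$ and for $C(\eta,\sigma)$. So
these two matrices have the same principal minors, and give the same traces
in words with $\diag(\eta)$.

To find the $\sigma_j$, fix $k$ and let $G=\bigwedge^kY$, a matrix with
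positive entries. For $h\ge1$, the diagonal entries of $G^h$ are positive,
and their sum has valuation $h(q_1+\dots+q_k)$. So each has at least this
valuation. Equality holds for the entry indexed by $[k]$, which has
$(\det Y_{[k]})^h$ as a summand. It follows that
\[
\tr\Big(\big({\textstyle\bigwedge^k}M\big)\,G^h\Big)
=\sum_{|J|=k}\det M'_J\prod_{j\in J}\eta_j^h
\]
is positive, of valuation $\sum_{j\le k}(p_j+hq_j)$. For large $h$, the
terms with $J\ne[k]$ have larger valuation than this. Hence $\det M'_{[k]}$
is positive, of valuation $p_1+\dots+p_k$.

By Jacobi's identity,
$\det Z'_{\{k+1,\dots,n\}}=\det M'_{[k]}/\det M$ for $0\le k\le n$. This is
positive, of valuation $-\sum_{j>k}p_j$. Dividing consecutive minors and
using~\eqref{eq:cauchy}, we find that $\sigma_j$ is positive and
\[ \val\sigma_j=-p_j-\mu_j(q). \]

\medskip\noindent\emph{The word.}
On the circle $\RR/\ZZ$, put the letter $Y$ at the multiples of $1/b$ and
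the letter $Z$ at the multiples of $1/a$, with $Y$ before $Z$ at $0$.
Consider the trace of the resulting cyclic word. The letter $Y$ at
$(l-1)/b$ is followed by $\lceil la/b\rceil-\lceil(l-1)a/b\rceil$ letters
$Z$. So~\eqref{eq:trace} shows that the valuation of the trace is
$T_{-a,b}(p,q-\lambda(p))$. The letter $Z$ at $(l-1)/a$ is followed by
$\lfloor lb/a\rfloor-\lfloor(l-1)b/a\rfloor$ letters $Y$.
So~\eqref{eq:trace}, applied to $C(\eta,\sigma)$, shows that the same
valuation is $T_{b,a}(q,-p-\mu(q))$.
\end{proof}

We now choose a series of moves along which the hypothesis of
Lemma~\ref{lem:nni} always holds.

\begin{lem}\label{lem:support}
Let $N$ be the minimal polytope of $V$ with $\prec$-least vertex
$(p,r+\lambda(p))$. For every primitive $w=(a,b)$ with $b>0$,
\[ \min_{z\in N}w(z_1)=T_{a,b}(p,r). \]
\end{lem}

\begin{proof}
The space $V$ is invariant under monomial changes of the coordinates $x,y$,
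and $N$ is minimal for every order. So Lemmas~\ref{lem:pu}
and~\ref{lem:interleave} apply to $N$ in the coordinates given by any basis
$(u,v)$. Let $z(u,v)$ be the least vertex of $N$ in these coordinates. It
determines a configuration. If $w=a'u+b'v$ with $b'>0$, let $T(u,v)$ be the
value of $T_{a',b'}$ on this configuration. Shears do not change the order,
so $T(u,v+ku)=T(u,v)$ by~\eqref{eq:shear}.

By symmetry, $N$ has the same projection $N_1$ to each of the $n$ planes.
Call a nonzero real linear form \emph{critical} if it takes equal values at
two distinct lattice points of $N_1$. There are finitely many critical
directions, all rational. For noncritical $\omega$, let $z(\omega)$ be the
lattice point of $N$ that minimizes $(\omega(z_1),\dots,\omega(z_n))$
lexicographically. It is constant between consecutive critical directions.
By Lemma~\ref{lem:interleave}, $z(u+\epsilon v)=z(u,v)$ for small
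$\epsilon>0$.

Subdivide the cone spanned by $(1,0)$ and $w$ by primitive vectors
\[ (1,0)=u_0,\ u_1,\ \dots,\ u_k=w, \]
so that consecutive vectors form bases and every critical direction in the
cone occurs. Then $T(u_0,u_1)=T_{a,b}(p,r)$.

Let $(u,v)=(u_i,u_{i+1})$. There is no critical direction strictly between
$u$ and $v$, so
\[ z(u,v)=z(v,u)=z(u+v,u)=z(u+v,-u). \]
Write this vertex as $(\bar p,\bar q)$ in the coordinates $(u,v)$. The first
equality shows that $\bar p$ and $\bar q$ are both nondecreasing. Let
$(\hat p,\hat r)$ be the configuration for the basis $(u+v,u)$, so that
$\hat p=\bar p+\bar q$. The last equality and~\eqref{eq:pu} give
$\hat r+\lambda(\hat p)=\hat r^*+\mu(\hat p)$. Adding the first $j$ entries,
\[
\sum_{l\le j}(\hat r^*_l-\hat r_l)+\sum_{l\le j<l'}\delta_{ll'}(\hat p)=0 .
\]
Both sums are nonnegative, so $\delta_{j,j+1}(\hat p)=0$. Thus
$(\bar p,\bar q)$ satisfies the hypothesis of Lemma~\ref{lem:nni}.

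The configuration for $(u,v)$ is $(\bar p,\bar q-\lambda(\bar p))$, and the
one for $(v,u)$ is $(\bar q,\bar p-\lambda(\bar q))$. By~\eqref{eq:pu}, the
one for $(v,-u)$ is
\[
\big(\bar q,\ -(\bar p-\lambda(\bar q))^*-\mu(\bar q)-\lambda(\bar q)\big).
\]
Since $\lambda(\bar q)+\mu(\bar q)$ is constant on blocks, this is the same
multiset as $(\bar q,-\bar p-\mu(\bar q))$.

If $i<k-1$, then $w=-a'u+b'v$ with $a',b'\ge1$, and Lemma~\ref{lem:nni}
gives $T(u,v)=T(v,-u)$. Since $u_{i+2}+u_i$ is a multiple of $u_{i+1}$, a
shear gives $T(u_i,u_{i+1})=T(u_{i+1},u_{i+2})$. If $i=k-1$, then $w=v$, and
Lemma~\ref{lem:nni} gives $T(u,v)=\bar q_1$. This is the minimum of $w(z_1)$
on $N$, because the vertex is $z(w,u)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:toric}]
Let $(p,r)$ be a configuration, let $g=(p,r+\lambda(p))$, and let $N$ be the
minimal polytope of $W$ with $\prec$-least vertex $g$. By
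Lemma~\ref{lem:minimal}, $g$ is a trailing exponent of the
space~\eqref{eq:WP} if and only if $N\subseteq P^n$. In view of
Lemma~\ref{lem:pu} and the symmetry of $N$, it suffices to prove that
\[ \min_{z\in N}w(z_1)=h_w(p,r) \]
for every primitive $w=(a,b)$.

For $b=0$ this follows from Lemma~\ref{lem:pu} and symmetry.

Let $b>0$, and let $N(f)$, with $f\in V$, be the minimal polytope of $V$
with least vertex $g$. For large $K$, the polynomial
$\tilde f=f\prod_{i,j}(1-y_j/\alpha_i)^K$ lies in $W$ and has trailing
exponent $g$. Lemma~\ref{lem:minimal}, applied to $V$ and to $W$, gives
$N(f)\subseteq N\subseteq N(\tilde f)$. As $b>0$, the form $w(z_1)$ has the
same minimum on $N(f)$ and on $N(\tilde f)$. By Lemma~\ref{lem:support},
this minimum is $T_{a,b}(p,r)$.

Let $b<0$. The polytope $N$ is minimal for $\prec'$, with least vertex
$(p,r^*+\mu(p)+\varphi(p))$. In the coordinates $x,y^{-1}$, this vertex
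corresponds to the configuration $(p,-t^*)$. The same argument, with the
factors $1-\alpha_i/y_j$, gives the minimum
$T_{a,-b}(p,-t^*)=T_{a,-b}(p,-t)$.
\end{proof}

\section{Del Pezzo surfaces}\label{sec:dP}

We return to the complex numbers. The sequences of seven blow-ups of
$\PP^2$, at possibly infinitely near points, are parametrized by a smooth
irreducible variety. It carries a universal family of surfaces, with classes
$H,E_1,\dots,E_7$, and its general member is a del Pezzo surface. For fixed
$D$, $m$, and $n$, semicontinuity shows that $h^0(L(D,m))$ is constant on a
dense open subset. We call this constant the \emph{generic value}.

We use two extension theorems. In both, $\calH\to C$ is a smooth projective
family of varieties over a smooth affine curve, $K$ is its canonical class,
and the subscript $0$ denotes restriction to a fiber $\calH_0$.

\begin{enumerate}
\item[(E1)] (A case of de Fernex and Hacon~\cite[Thm.~4.5]{dFH}.) Suppose
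that $N^1(\calH/C)\to N^1(\calH_0)$ is onto. Let $\Delta$ be an effective
$\QQ$-divisor whose support does not contain $\calH_0$. Suppose that
$(\calH_0,\Delta_0)$ is klt and canonical, that $\Delta_0$ and
$K_0+\Delta_0$ are big, and that the stable base locus of $K+\Delta$
contains no component of $\Delta_0$. If $M$ is a line bundle with
$M_0\equiv j(K_0+\Delta_0)$ for an integer $j>1$, then every section of
$M_0$ extends to $\calH$.
\item[(E2)] (Ohsawa--Takegoshi, in Siu's form; see~\cite[Thm.~2.1]{Pau}.)
Over a disc around $0$, let $M$ be a line bundle with a singular metric of
semipositive curvature whose restriction to $\calH_0$ is well defined. Then
every square integrable section of $K_0+M_0$ extends to a section of $K+M$
near $\calH_0$.
\end{enumerate}

\begin{lem}\label{lem:deform}
Let $S_0$ be a member of the family such that $-K_{S_0}$ is nef and
$D\cdot R\ge0$ for every $(-2)$-curve $R$ on $S_0$. Then
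$h^0(S_0^{[n]},L(D,m))$ is the generic value.
\end{lem}

\begin{proof}
Choose a smooth affine curve $C$ in the parameter space, with trivial
canonical bundle, through the point $0$ that represents $S_0$. We choose it
so that all other fibers are del Pezzo surfaces on which the generic value
is attained. Let $\calH\to C$ be the relative Hilbert scheme and
$L=L(D,m)$. By semicontinuity, it suffices to show that every section of
$L_0$ extends to a neighborhood of $\calH_0$.

Let $\pi$ be the birational morphism from $\calH$ to the relative symmetric
power of the anticanonical model of the family. Then $-K$ is the pull-back
under $\pi$ of an ample class. Let $\Gamma\subset\calH_0$ consist of the
subschemes with at most $n-2$ distinct points outside the $(-2)$-curves. It
is a closed union of fibers of $\pi$, of codimension at least two in
$\calH_0$.

Outside $\Gamma$, an irreducible curve contracted by $\pi$ is of one of two
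kinds. If it is contracted by the Hilbert--Chow morphism, then $L$ has
positive degree on it. Otherwise, it is traced by one point moving on a
$(-2)$-curve $R$, the other points being fixed away from $R$, and then $L$
has degree $D\cdot R\ge0$. So $L$ is $\pi$-nef outside $\Gamma$. By the
relative basepoint-free theorem~\cite[Thm.~3.24]{KM}, a multiple $kL$ is
$\pi$-generated outside $\Gamma$. Hence $kL-lK$ is globally generated
outside $\Gamma$ for some $l>0$. Fix $G\in|kL-lK|$ not containing $\calH_0$.

For large $j$, take a general $G'\in|-(2kj-l)K|$, so that $G'_0$ is smooth,
and put
\[ \Delta=\frac{G+G'}{kj},\qquad\text{so that}\qquad
   j(K+\Delta)\sim_{\QQ}L-jK. \]
The multiplicity of $\Delta_0$ is less than one at every point, so
$(\calH_0,\Delta_0)$ is klt and canonical. Both $\Delta_0$ and
$K_0+\Delta_0$ are big. The stable base locus of $K+\Delta$ lies in
$\Gamma$. All line bundles on $\calH_0$ extend to $\calH$, by Fogarty's
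description. So (E1) shows that all sections of $(L-jK)_0$ extend, for
every large $j$.

We descend to $j=0$ by the argument from Siu's proof of the invariance of
plurigenera. Suppose that all sections of $(L-(j+1)K)_0$ extend, and let
$\sigma\ne0$ be a section of $(L-jK)_0$. On a weak del Pezzo surface of
degree two, the anticanonical system has no base points. Hence $-K_0$ is
generated by sections $\theta_i$. The extensions of the products
$\sigma\theta_i$ define a singular metric of semipositive curvature on
$M=L-(j+1)K$ near $\calH_0$. In this metric, the squared norm of $\sigma$ is
$\int(\sum_i|\theta_i|^2)^{-1}<\infty$. By (E2), $\sigma$ extends to a
section of $K+M=L-jK$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dP}]
Start with the fan of $\PP^2$, with rays $(1,0)$, $(0,1)$, $(-1,-1)$. Insert
in turn the rays $(-1,0)$, $(-1,1)$, $(-1,2)$, $(0,-1)$, $(-1,-2)$, and then
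blow up two distinct points of $D_{(1,0)}$ that are not torus fixed. Call
the result $X$, and let $E_1,\dots,E_7$ be the total exceptional classes, in
this order. The table gives the classes of the boundary curves of $X$, and
coefficients $c_w$ for which $D=\sum c_wD_w-k_6E_6-k_7E_7$.
\[
\begin{array}{|c|c|c|}\hline
w&\text{class of the proper transform}&c_w\\ \hline
(1,0)&H-E_4-E_6-E_7&0\\
(0,1)&H-E_1-E_2-E_3&0\\
(-1,2)&E_3&d-k_1-k_2-k_3\\
(-1,1)&E_2-E_3&d-k_1-k_2\\
(-1,0)&E_1-E_2&d-k_1\\
(-1,-1)&H-E_1-E_4-E_5&d\\
(-1,-2)&E_5&2d-k_4-k_5\\
(0,-1)&E_4-E_5&d-k_4\\ \hline
\end{array}
\]
These eight curves add up to $-K_X$ and have self-intersection $-1$ or $-2$,
so $-K_X$ is nef. Any further $(-2)$-curve would be disjoint from them, and
so would lie in a fiber of $y\colon X\to\PP^1$ over $\CC^*$. But the
components of those fibers have self-intersection $0$ or $-1$. Since $D$ is
in standard form, it is nonnegative on the six $(-2)$-curves in the table.

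Lemma~\ref{lem:deform} therefore applies to $X$. It also applies to $S$,
which has no $(-2)$-curves. Hence $L(D,m)$ has the same number of sections
on $S^{[n]}$ and on $X^{[n]}$, and Theorem~\ref{thm:toric} computes the
latter. Finally,
\[
T_{a,1}(p,r)=\min_j\,(ap_j+r_j),\qquad
T_{-1,2}(p,r)=\min_{i\le j}\big(r_i+r_j-\min\{p_j,p_i+m\}\big),
\]
so~\eqref{eq:system} is the system in the statement.
\end{proof}

For example, let $S$ be a cubic surface, $n=2$, $D=-2K_S$, and $m=3$. Then
$d=6$, $k_1=\dots=k_6=2$, and $k_7=0$. Written as multisets of points
$(p_j,r_j)$, the solutions are
\[
\{(0,0),(2,2)\},\quad\{(0,1),(2,1)\},\quad
\{(0,1),(3,2)\},\quad\{(0,1),(4,2)\}.
\]
So there are four independent sections. They are accounted for by the four
coordinates of the third point in which a secant line meets $S$.

\section{Effective cones}\label{sec:cone}

The system~\eqref{eq:system} need not be convex in the coordinates $(p,r)$.
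It becomes convex after the piecewise unimodular substitution
$q=r+\lambda(p)$.

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
We first check that $h_w$ is concave in $(p,q,m,e_1,\dots,e_s)$ on the cone
where $p$ is nondecreasing and $m\ge0$. This is clear for $b=0$. For $b>0$,
consider a summand
\[ r_j+(p_j-p_i-m)_+=q_j-\sum_{l<j}(m-p_j+p_l)_++(p_j-p_i-m)_+ . \]
If $i\ge j$, the last term is zero. If $i<j$, it combines with the term
$l=i$ to give the linear function $p_j-p_i-m$. So each summand is concave,
and hence so is $h_w$. For $b<0$, we have $-t_i=-q_i-\mu_i(p)-\varphi_i(p)$.
We pair this with the term $(p_j-p_i-m)_+$ of the step that leaves $i$, and
argue in the same way.

The functions $h_w$ are also homogeneous and piecewise linear, with integer
coefficients. Hence the tuples $(D,m,p,q)$ with $m\ge0$ and
$(p,q)\in\calP(D,m)$ form a rational polyhedral cone $\mathcal C$. (In the
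del Pezzo case we include the inequalities of the standard form.) Taking
$j_0=\dots=j_b$ in the traces and using $r\le q\le t$, we see that
$\calP(D,m)\subseteq P^n$. So $\calP(D,m)$ is a polytope.

By the proof of Theorem~\ref{thm:toric}, the trailing exponents of the
sections of $L(kD,km)$ on $X^{[n]}$ are lattice points of $k\calP(D,m)$, and
they include all those with $p$ strictly increasing. If $L(D,m)$ is big,
then $\calP(D,m)$ has dimension $2n$, and so it is the Newton--Okounkov body
for the trailing exponent valuation.

For a del Pezzo surface $S$, we transport this valuation by specialization.
First suppose that the blown-up points of $S$ have algebraically independent
coordinates over the field of definition of $X$. Then $S$ is a base change
of the generic member of the family. By Lemma~\ref{lem:deform}, the sections
of all multiples of $L(D,m)$ specialize onto those on $X^{[n]}$, so
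specialization followed by the trailing exponent gives the same values. For
an arbitrary $S$, Lemma~\ref{lem:deform} places its graded section ring in a
flat family with this one. In the del Pezzo case, the second assertion
of~(a) is meant in this sense, that is, up to a deformation that preserves
all the numbers $h^0(L(kD,km))$.

For (b), first let $D$ be rational. If a multiple of $D^{[n]}-\frac12B$ has
a section, then $\calP(D,1)\ne\emptyset$ by Theorem~\ref{thm:toric}
or~\ref{thm:dP}. Conversely, if $\calP(D,1)$ is nonempty, then some dilate
$\calP(kD,k)$, with $kD$ integral, contains a lattice point. This gives an
integral solution $(p,r)$. The system depends only on the multiset of points
$(p_j,r_j)$, so sorting $r$ inside the blocks of $p$ gives a configuration
that satisfies it. Hence $L(kD,k)$ has a section.

Now let $D$ be real. The set of $D$ with $\calP(D,1)\ne\emptyset$ is a slice
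of a projection of $\mathcal C$, so it is a rational polyhedron. Each of its
points is a convex combination of its rational points, and thus gives a
class in the effective cone. Conversely, a class in the effective cone lies
in a cone spanned by finitely many integral effective classes. It is
therefore a limit of rational effective classes with $m=1$, in standard form
if required, and the polyhedron is closed.
\end{proof}

\section{Concluding remarks and open problems}\label{sec:remarks}

Question~\ref{q} remains open for del Pezzo surfaces of degree one. One more
blow-up on $D_{(1,0)}$ turns that curve of our model $X$ into a
$(-3)$-curve. Theorem~\ref{thm:toric} still applies, and by semicontinuity
it gives an upper bound for the general surface of degree one. But $-K_X$ is
no longer nef, and Lemma~\ref{lem:deform} does not apply.

For a toric surface, each basis of $\ZZ^2$ gives its own polytope
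$\calP(D,m)$, and the maps~\eqref{eq:pu} give bijections between the
lattice points that we count. The series of moves in
Lemma~\ref{lem:support} depends on the point. It would be good to have one
explicit finite dissection that realizes these bijections, like the one
found in~\cite{FPRR} for cubic graphs. We also do not know whether there are
similar trace formulas for moduli spaces of sheaves of higher rank.

\end{document}
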